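# The inviscid limit for spherically symmetric compressible flow with constant viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the vanishing viscosity limit from the isentropic Navier–Stokes equations with constant viscosity coefficients to the Euler equations, for spherically symmetric flow in all of $\mathbb R^N$. The result holds for every $N\ge2$, every $\gamma>1$, every far-field density $\bar\rho\ge0$, and all radial initial data of finite relative energy. This solves a problem left open by Chen and Wang. The viscous and inviscid problems have the same initial data, which may be discontinuous, unbounded, or contain vacuum. The limit satisfies a renormalized local energy inequality. The proof replaces the usual estimate on the density gradient by a viscosity-uniform estimate on the effective viscous flux.

## 1. Introduction

Consider, in $\mathbb R^N$ with $N\ge 2$, the system

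$$
\partial_t\rho+\operatorname{div}(\rho U)=0,\qquad
\partial_t(\rho U)+\operatorname{div}(\rho U\otimes U)+\nabla p=\varepsilon\big(\mu\Delta U+(\mu+\lambda)\nabla\operatorname{div}U\big).\tag{1.1}
$$

Here $p=\kappa\rho^\gamma$ with $\gamma>1$, and $\mu,\lambda$ are constants with $2\mu+\lambda>0$. The case $\varepsilon=0$ is the Euler system. Put
$$n=N-1,\qquad r=|x|,\qquad \hat x=x/r,\qquad \theta=\tfrac{\gamma-1}{2}.$$
We study radial flows $\rho=\rho(t,r)$, $U=u(t,r)\hat x$. For these $\Delta U=\nabla\operatorname{div}U$. By scaling we may assume $2\mu+\lambda=1$ and $\kappa=\theta^2/\gamma$.

### Known results

In one dimension, Chen and Perepelitsa [CP1] proved the inviscid limit for constant viscosity and large data. They require smooth positive approximate densities with $\varepsilon^2\int|\partial_x\rho_0^\varepsilon|^2(\rho_0^\varepsilon)^{-3}\le C$.

Radial finite-energy Euler solutions with zero far-field density were constructed by artificial approximations in [LW, CP2, CS, S].

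Chen and Wang [CW, Theorems 2.2 and 2.4] treated positive far-field density. They obtained radial Euler solutions, satisfying the global energy inequality, as limits of Navier–Stokes solutions. Their viscosities are degenerate and satisfy the Bresch–Desjardins (BD) relation, and their data are regularized so that $\varepsilon\nabla\sqrt{\rho_0^\varepsilon}\to0$ in $L^2$. In [CW, Remark 2.7] they state the constant-viscosity case as an open problem, because the BD estimate on the density gradient is then unavailable.

Their approach has since been extended to self-gravitation, general pressure laws and Riesz interactions [CHWY, CHLWW, CCCY]. Recent inviscid limits near expanding solutions [HXY] and near planar shocks [CCVW] also use degenerate viscosities. To my knowledge, the constant-viscosity problem has remained open.

### Definitions

Fix $\bar\rho\ge0$ and let $p_*=p(\bar\rho)$. The relative internal energy is

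$$
e(\rho)=\frac{p(\rho)-p_*-p'(\bar\rho)(\rho-\bar\rho)}{\gamma-1}=\rho\int_{\bar\rho}^{\rho}\frac{p(s)-p_*}{s^2}\,ds.\tag{1.2}
$$

A *state* is a radial pair $(\rho,V)$ with $\rho\ge0$ and $V=0$ a.e. on $\{\rho=0\}$. We write $V=\sqrt\rho\,u\hat x$, so the momentum is $\sqrt\rho\,V$. The energy is
$$E(\rho,V)=\int_{\mathbb R^N}\big(\tfrac12|V|^2+e(\rho)\big).$$
Let $G=\{t>0,\ x\ne0\}$. Let $\mathcal X$ be the metrizable space $L^\gamma_{\rm loc}\times L^2_{\rm loc}$ on $[0,\infty)\times\mathbb R^N$, so convergence in $\mathcal X$ holds up to the origin and up to $t=0$. Unmarked space or space-time integrals are taken with respect to $dx$ or $dx\,dt$.

A *finite-energy solution* with data $(\rho_0,V_0)$ is a pair $(\rho,V)\in\mathcal X$, which is a state for a.e. $t$, such that

$$
\begin{aligned}
&\iint(\rho\,\phi_t+\sqrt\rho\,V\cdot\nabla\phi)+\int\rho_0\phi(0)=0,\\
&\iint(\sqrt\rho\,V\cdot\xi_t+V\otimes V:\nabla\xi+p\operatorname{div}\xi)+\int\sqrt{\rho_0}\,V_0\cdot\xi(0)=\varepsilon\iint\operatorname{div}U\operatorname{div}\xi,\\
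&E(\rho,V)(t)+\varepsilon\int_0^t\!\!\int|\nabla U|^2\le E(\rho_0,V_0)\quad\text{for a.e. }t.
\end{aligned}\tag{1.3}
$$

Here $\phi$ and $\xi$ range over all scalar and vector test functions in $C_c^1([0,\infty)\times\mathbb R^N)$. If $\varepsilon>0$, we require $V=\sqrt\rho\,U$ with $U$ radial and $U\in L^2(0,T;H^1_{\rm loc}(\mathbb R^N))$ for all $T$. If $\varepsilon=0$, the viscous terms are omitted, and this is [CW, Definition 2.1].

Let $\pi$ be the probability measure on $(-1,1)$ with density proportional to $(1-z^2)^\Lambda$, where $\Lambda=\frac{1-\theta}{2\theta}>-\frac12$. The weak entropy pairs [LPT] are

$$
\eta^\psi=\rho\int\psi(u+\rho^\theta z)\,d\pi,\qquad q^\psi=\rho\int(u+\theta\rho^\theta z)\,\psi(u+\rho^\theta z)\,d\pi .\tag{1.4}
$$

Their geometric source is $S^\psi=(1-u\partial_u)(q^\psi-u\eta^\psi)$. The entropy production
$$\mathcal M^\psi=\partial_t\eta^\psi+\operatorname{div}(q^\psi\hat x)-\tfrac nrS^\psi$$
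vanishes for smooth radial Euler flows. The choice $\psi=s^2/2$ gives
$$\eta^*=\tfrac12\rho u^2+\tfrac{p}{\gamma-1},\qquad q^*=(\eta^*+p)u,\qquad S^*=0.$$

Fix an even smooth $\Psi_*$ with $\Psi_*=s^2/2$ on $[-1,1]$, $0\le\Psi_*''\le1$, and $\Psi_*''$ compactly supported. Let $\mathcal M_K$ be the production for $\psi=K^2\Psi_*(s/K)$. This entropy equals $\eta^*$ where $|u|+\rho^\theta\le K$.

In the spirit of [BCW], we say that the *renormalized energy inequality* holds if each $\mathcal M_K$, $K\ge1$, is a Radon measure on $G$ and its positive part satisfies

$$
\lim_{K\to\infty}\mathcal M_K^+(\mathcal K)=0\quad\text{for every compact }\mathcal K\subset G.\tag{1.5}
$$

### Results

**Theorem 1.** *Let $N\ge2$, $\gamma>1$ and $\bar\rho\ge0$, and let $(\rho_0,V_0)$ be any state of finite energy. There are global finite-energy solutions $(\rho^\varepsilon,V^\varepsilon)$ of (1.1), $0<\varepsilon\le1$, all with data $(\rho_0,V_0)$, with the following properties.*

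*(a) Every sequence $\varepsilon\to0$ has a subsequence along which $(\rho^\varepsilon,V^\varepsilon)$ converges strongly in $\mathcal X$ to a finite-energy solution of the Euler equations with data $(\rho_0,V_0)$.*

*(b) Every such limit satisfies (1.5). Consequently*
$$\partial_t\eta^*+\operatorname{div}(q^*\hat x)\le0$$
*on every open subset of $G$ on which $q^*$ is locally integrable.*

The theorem rests on a compactness result that assumes only bounded energy. An *annular flow* is a global smooth radial solution of (1.1) with $0<\varepsilon\le1$ on
$$\Omega=\{a<|x|<b\},\qquad 0<a\le1,\quad b\ge3,$$
with $\rho>0$, and with $U=0$ on $\partial\Omega$. We extend it by $(\rho,U)=(\bar\rho,0)$ outside $\Omega$.

A sequence of annular flows is *exhausting* if $a_j\to0$, $b_j\to\infty$, and the initial energies are bounded. It *has data* $(\rho_0,V_0)$ if the initial states converge to $(\rho_0,V_0)$ in $(L^\gamma_{\rm loc}\times L^2_{\rm loc})(\mathbb R^N)$ and their energies converge to $E(\rho_0,V_0)$.

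**Theorem 2.** *Every exhausting sequence with $\varepsilon_j\to0$ is precompact in $\mathcal X$, and its limit points satisfy the conclusions of Theorem 1(b). If the sequence has data $(\rho_0,V_0)$, its limit points are finite-energy Euler solutions with these data.*

Theorem 1 contains the existence theorem [CW, Theorem 2.2]. It goes beyond [CW] in three ways.

1. The viscosities are constant, which settles the problem in [CW, Remark 2.7].
2. The data need no preparation and no condition on the density gradient. Such a condition is imposed even in the one-dimensional theorem of [CP1].
3. The limit satisfies a local entropy condition, also when $\bar\rho>0$. In particular, the classical energy inequality holds in $G$ wherever the solution is locally bounded.

As in [CW], the viscous solutions are limits of annular flows. I make no claim about other weak solutions or about degenerate viscosities. I also do not obtain the bound on $\rho|u|^3$ proved in [CW] for BD viscosities. The proof does not need it, but its absence is the reason for the renormalized form of (b).

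### Method

Let $P=p-\varepsilon\operatorname{div}U$. Up to sign, this is the effective viscous flux of Hoff and Lions [H2, L]. It satisfies a parabolic equation, as exploited in one dimension in [CDNP].

We test that equation with a bounded function of $P$, as in the $L^1$ theory of Boccardo and Gallouët [BG]. After subtracting an exact time derivative, every source term is controlled by the energy dissipation (Proposition 6). We then evaluate the entropy flux at $P$ instead of $p$. The resulting identity contains no derivative of $\rho$ (Proposition 8).

## 2. Quoted results

**(F1) Annular flows exist.** Smooth radial data on $\overline\Omega$, with $\rho_0>0$ constant near each boundary sphere and $U_0\in C_c^\infty(\Omega)$, generate an annular flow. For global classical solvability with $N\ge2$ and $\gamma>1$, see [DWYZ]. Positivity follows from the continuity equation. Higher regularity is standard, since the compatibility conditions hold to all orders.

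**(F2) Compensated compactness** [M, T]. Let $(\eta_j,q_j)$ and $(\tilde\eta_j,\tilde q_j)$ be planar vector fields bounded in $L^s_{\rm loc}$, $s>2$. Suppose each divergence is a sum of a sequence tending to zero in $H^{-1}_{\rm loc}$ and a sequence bounded in $L^1_{\rm loc}$. Then the determinant $\eta_j\tilde q_j-\tilde\eta_jq_j$ commutes with weak limits.

**(F3) Reduction for bounded support** [D, DCL, C, LPT, LPS]. Let $\gamma>1$, and let $\langle\cdot\rangle$ denote integration against a probability measure with bounded support in $\{(\rho,u):\rho\ge0\}$. Suppose that

$$
\langle\eta\tilde q-\tilde\eta q\rangle=\langle\eta\rangle\langle\tilde q\rangle-\langle\tilde\eta\rangle\langle q\rangle\tag{2.1}
$$

for any two pairs (1.4) with generators in $C_c^\infty(\mathbb R)$. Then the measure is a Dirac mass or is supported in $\{\rho=0\}$.

**(F4) Products** (a special case of [L, Lemma 5.1]). Locally in the $(t,r)$-plane, let $f_j\rightharpoonup f$ in $L^2_tL^s_r$ and $h_j\rightharpoonup h$ in $L^2_tL^{s'}_r$, where $1<s<\infty$ and $1/s+1/s'=1$. If $\partial_tf_j$ is bounded in $L^1_tW^{-1,1}_r$ and $\partial_rh_j$ is bounded in $L^2_tL^1_r$, then $f_jh_j\to fh$ in distributions.

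**(F5) Renormalization** (from the commutator lemma of [DL]). Locally, let $U\in L^2_tH^1_x$, $g\in L^s$ with $s>4$, and $\partial_tg+\operatorname{div}(gU)=f\in L^{s'}$. Then
$$\partial_tg^2+\operatorname{div}(g^2U)=2gf-g^2\operatorname{div}U.$$

## 3. Uniform estimates

Consider an annular flow with initial energy at most $E$. Constants may depend on $N,\gamma,\bar\rho,E$ and on fixed times, compact sets and cutoffs. They never depend on $\varepsilon,a,b$. In estimates on a compact $\mathcal K\subset G$, we assume that $(0,\infty)\times\Omega$ contains a fixed neighbourhood of $\mathcal K$.

Write $\dot f=f_t+uf_r$ and $d=\operatorname{div}U=u_r+nu/r$. The equations become

$$
\dot\rho=-\rho d,\qquad \rho\dot u=-P_r,\qquad P=p-\varepsilon d .\tag{3.1}
$$

We have $|\nabla U|^2=u_r^2+nu^2/r^2$ and $r^n(d^2-|\nabla U|^2)=n(r^{n-1}u^2)_r$. Hence $\int d^2=\int|\nabla U|^2$, and the energy identity gives

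$$
E(\rho,V)(t)+\varepsilon\int_0^t\!\!\int|\nabla U|^2=E(\rho,V)(0),\qquad \sup_t\int_{|x|<R}(\rho+p+\rho u^2)\le C_R.\tag{3.2}
$$

In particular $\|\varepsilon d\|_{L^2_{t,x}}\le C\sqrt\varepsilon$. For Lipschitz $\phi(t,r)$ vanishing at $r=a$ and $r=b$, (3.1) gives

$$
\frac{\mathrm d}{\mathrm dt}\int_\Omega\rho u\phi=\int_\Omega\Big(\rho u\dot\phi+P\big(\phi_r+\tfrac nr\phi\big)\Big).\tag{3.3}
$$

**Lemma 3.** *For $0<\sigma\le1$, we have $\int_0^T\!\int_{|x|<\sigma}(\rho u^2+p)\le C\sqrt\sigma$.*

*Proof.* The region $|x|<\min(a,\sigma)$ contributes at most $C\sigma^N$, so assume $a<\sigma$. In (3.3) take $\phi=\min(r-a,\sigma)\chi(r)$, where the cutoff $\chi$ equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$.

For $a<r<2$ we have $\phi\ge0$ and $\phi_r=\mathbf 1_{r<a+\sigma}$. The time-boundary terms are $O(\sigma)$, and so are the inviscid terms on $2<r<3$. The viscous term is at most
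$$C\|\varepsilon d\|_{L^2}\,\|\min(1,\sigma/r)\|_{L^2(|x|<3)}\le C\sqrt\sigma.\qquad\square$$

The next estimate is standard; compare [CP1, Lemma 3.3].

**Lemma 4.** *For compact $\mathcal K\subset G$, we have $\iint_{\mathcal K}\rho^{\gamma+1}\le C$.*

*Proof.* The mass coordinate $X=\int_a^r\rho s^n\,ds$ is locally bounded, and satisfies $\dot X=0$ and $X_r=\rho r^n$. In (3.3) take $\phi=\chi X$, where $\chi(t,r)\ge0$ is a cutoff equal to $1$ on $\mathcal K$. By (3.2), $\iint\chi\rho P\,r^n\le C$. Therefore
$$\kappa\iint\chi\rho^{\gamma+1}r^n\le C+C\Big(\iint\chi\rho^2r^n\Big)^{1/2}.$$
The last term can be absorbed because $\gamma+1>2$. $\square$

**Lemma 5.** *Suppose an exhausting sequence $(\rho_j,V_j)$ converges in $(L^\gamma_{\rm loc}\times L^2_{\rm loc})(G)$ to $(\rho,V)$, with $V=0$ on $\{\rho=0\}$. Then it converges in $\mathcal X$.*

*Suppose also that it has data $(\rho_0,V_0)$. Assume either that $\varepsilon_j\to0$, or that $\varepsilon_j=\varepsilon$ is fixed, $U_j\rightharpoonup U$ in $L^2(0,T;H^1_{\rm loc})$ for all $T$, and $V=\sqrt\rho\,U$. Then the limit is a finite-energy solution with viscosity $0$ or $\varepsilon$, respectively.*

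*Proof.* Lemma 3 and (3.2) make the contributions near $x=0$ and near $t=0$ uniformly small. This gives convergence in $\mathcal X$.

The extended flows satisfy the continuity equation in all of $\mathbb R^N$, and it passes to the limit. The energy inequality follows by lower semicontinuity. The momentum equation passes to the limit for test fields vanishing near $x=0$.

Now let $\xi$ be a general test field. For fields that are even in $x$, each term of the momentum equation vanishes by parity. Subtracting such a field, we may assume $\xi(t,0)=0$. Cutting $\xi$ off near the origin at scale $\sigma$ then gives fields with uniformly bounded derivatives. Let $\sigma\to0$ and use dominated convergence. $\square$

We now prove the key estimate.

**Proposition 6.** *Let $w:\mathbb R\to[0,\infty)$ be continuous, with*
$$w(y)\le\frac1{|y|+\varepsilon},\qquad\int_{\mathbb R}w\,dy\le A.$$
*Then, for $0<\tau<T$,*

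$$
\varepsilon\int_\tau^T\!\!\int_\Omega w(P)\frac{P_r^2}{\rho}\le C(A,\tau,T).\tag{3.4}
$$

*Proof.* Since $\nabla U$ is symmetric, $\dot d=\operatorname{div}\dot U-|\nabla U|^2$. Also $\dot U=-\nabla P/\rho$ and $\dot p=-\gamma pd$. Hence

$$
\dot P=\varepsilon\operatorname{div}\Big(\frac{\nabla P}{\rho}\Big)+\varepsilon|\nabla U|^2-\gamma pd .\tag{3.5}
$$

On $\partial\Omega$ we have $\dot u=0$, so $P_r=0$ there.

Define $\Phi\ge0$ by $\Phi''=w$ and $\Phi(p_*)=\Phi'(p_*)=0$. Then $|\Phi'|\le A$, and

$$
z\,|\Phi'(y)-\Phi'(z)|\le C|y-z|\qquad(z\ge0,\ y\in\mathbb R).\tag{3.6}
$$

Indeed, if $|y-z|<z/2$, then $w\le2/z$ between $y$ and $z$. Otherwise $z\le2|y-z|$, and we use the bound on $\Phi'$.

Next we bound $\Phi(P)$. We have $\Phi(y)\le A|y-p_*|$. If $\bar\rho>0$, then (3.6) with $z=p_*$ also gives $\Phi(y)\le C|y-p_*|^2$. Thus $\Phi(p(\rho))\le Ce(\rho)$, whether or not $\bar\rho=0$. Since $\Phi''\le1/\varepsilon$,

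$$
\Phi(P)\le\Phi(p-\varepsilon d)+\Phi(p+\varepsilon d)\le2\Phi(p)+\varepsilon d^2\le Ce(\rho)+\varepsilon d^2 .\tag{3.7}
$$

Set
$$B(z)=\Phi(z)-\gamma z\Phi'(z),\qquad F(\rho)=\rho\int_{\bar\rho}^\rho\frac{B(p(s))}{s^2}\,ds .$$
By (3.6) with $y=p_*$, we have $|B(z)|\le C|z-p_*|$ for $z\ge 0$. So $|F|\le Ce$ by (1.2). Moreover $\rho F'-F=B(p)$, and hence
$$\frac{\mathrm d}{\mathrm dt}\int_\Omega F(\rho)=-\int_\Omega B(p)\,d.$$

We also have $\frac{\mathrm d}{\mathrm dt}\int_\Omega\Phi(P)=\int_\Omega(\Phi'(P)\dot P+\Phi(P)d)$. Inserting (3.5) and adding the two identities gives

$$
\begin{aligned}
&\frac{\mathrm d}{\mathrm dt}\int_\Omega\big(\Phi(P)+F(\rho)\big)+\varepsilon\int_\Omega w(P)\frac{P_r^2}\rho\\
&\qquad=\int_\Omega\Big(\big[\Phi(P)-\Phi(p)\big]d-\gamma p\big[\Phi'(P)-\Phi'(p)\big]d+\varepsilon\Phi'(P)|\nabla U|^2\Big).
\end{aligned}
$$

By (3.6) and $|P-p|=\varepsilon|d|$, the right side is at most $C\varepsilon\int|\nabla U|^2$.

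Multiply by a cutoff $0\le\zeta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\tau,T]$, and integrate in time. By (3.7), the left side of (3.4) is at most
$$C\iint|\zeta'|\,\big(e(\rho)+\varepsilon d^2\big)+C\varepsilon\iint|\nabla U|^2.$$
This is bounded by (3.2). $\square$

## 4. Entropy production without density gradients

Let $\Psi$ be smooth with $\Psi''$ compactly supported. For $K\ge1$ let $\psi(s)=K^2\Psi(s/K)$. Constants may depend on $\Psi$ but **not on $K$**. Thus
$$|\psi'|\le CK,\qquad|\psi''|\le C,\qquad|\psi'''|\le C/K,\qquad\operatorname{supp}\psi''\subset[-CK,CK].$$

Put $\beta=\theta/\gamma\in(0,\frac12)$ and $c(y)=(y_+/\kappa)^\beta$. Then $c(p)=\rho^\theta$ and $\sqrt\rho=Cp^{1/2-\beta}$. For all real $y$ define
$$W(y,u)=\int\psi'(u+c(y)z)\,d\pi,\qquad Q(y,u)=\int_0^yW(y',u)\,dy',\qquad S=Q-uQ_u .$$
We claim that

$$
Q(p(\rho),u)=\theta\rho^{1+\theta}\int z\,\psi(u+\rho^\theta z)\,d\pi .\tag{4.1}
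$$

Both sides vanish at $\rho=0$. Their $\rho$-derivatives agree, by $p'=\theta^2\rho^{2\theta}$ and the integration by parts formula
$$\int zf(z)\,d\pi=\frac\theta{1+\theta}\int(1-z^2)f'(z)\,d\pi.$$
Writing $\eta^\psi=\rho H(\rho,u)$, we obtain

$$
q^\psi=u\eta^\psi+Q(p,u),\qquad S^\psi=S(p,u),\qquad H_u=W(p,u),\qquad\rho^2H_\rho=Q_u(p,u).\tag{4.2}
$$

Finally, let $L_K=\kappa K^{1/\beta}$ and $\omega(y)=\min(y,1/y)^{\beta/2}$ for $y>0$.

**Lemma 7.** *For all real $y,y',u$,*

$$
|W|\le CK,\qquad |Q|+|S|\le CK|y|,\tag{4.3}
$$

$$
|S(y,u)-S(y',u)|\le C|y-y'|\,(K+|y|^\beta+|y'|^\beta).\tag{4.4}
$$

*For all $\rho\ge0$ and $P\in\mathbb R$, with $p=p(\rho)$ and $Y=|P|+\varepsilon$,*

$$
\sqrt\rho\,|W(P,u)-W(p,u)|\le C\,(|P-p|+\varepsilon)\,Y^{-1/2}\,\omega(Y/L_K).\tag{4.5}
$$

*Proof.* The bounds on $W$ and $Q$ are immediate.

Both $W_u$ and $Q_u$ vanish when $|u|>CK+c(y)$. They satisfy $|W_u|\le C$ and $|Q_u|\le C|y|$. For $y>0$, (4.1) also gives $|Q_u|\le CKy/c(y)$. Hence $|uQ_u|\le CK|y|$, which proves (4.3). Similarly $|S_y|=|W-uW_u|\le C(K+c(y))$, which proves (4.4).

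We turn to (4.5). The function $W$ is continuous and is independent of $y$ for $y\le0$. For $y>0$,
$$W_y=c'(y)\int z\,\psi''(u+c(y)z)\,d\pi .$$
The integral is $O(c(y)/K)$ because $\int z\,d\pi=0$. It is also $O((K/c(y))^{1/2})$, because $\pi(I)\le C|I|^{1/2}$ for every interval $I$. Since $c(y)/K=(y/L_K)^\beta$, it follows that

$$
|W_y|\le Cy^{\beta-1}\omega(y/L_K)\le Cy^{\beta-1}\max(y/Y,\,Y/y)^{\beta/2}\,\omega(Y/L_K).\tag{4.6}
$$

If $|P-p|+\varepsilon\le Y/4$, then $P$ and $p$ both lie in $[Y/2,5Y/4]$. In this case (4.5) follows from (4.6) and the mean value theorem.

Otherwise $Z:=\max(p,Y)\le5(|P-p|+\varepsilon)$. Integrating (4.6) over $(0,Z)$, we bound the left side of (4.5) by
$$CZ^{1/2-\beta}\,Z^\beta(Z/Y)^{\beta/2}\,\omega(Y/L_K)\le CZ\,Y^{-1/2}\omega(Y/L_K).\qquad\square$$

**Proposition 8.** *An annular flow satisfies*

$$
\mathcal M^\psi=\operatorname{div}(f\hat x)+g-\varepsilon h\,d^2+\mathcal R,\tag{4.7}
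$$

*where $|h|\le C$, and $h\ge0$ if $\Psi$ is convex. On each compact $\mathcal K\subset G$,*

$$
\|f\|_{L^2(\mathcal K)}+\|g\|_{L^1(\mathcal K)}\le CK\sqrt\varepsilon,\qquad\|\mathcal R\|_{L^1(\mathcal K)}\le C(\varepsilon+\mathcal D_K)^{1/2}\le C,\tag{4.8}
$$

*where*
$$\mathcal D_K=\varepsilon\int_0^\infty\!\!\int_\Omega d^2\,\omega\big((|P|+\varepsilon)/L_K\big).$$

*Proof.* By (3.1) and (4.2),
$$\partial_t\eta^\psi+\operatorname{div}(\eta^\psi U)=\rho\dot H=-Q_u(p,u)\,d-W(p,u)P_r .$$
By the chain rule and $u_r=d-nu/r$,
$$\operatorname{div}\big(Q(P,u)\hat x\big)=Q_u(P,u)\,d+W(P,u)P_r+\tfrac nrS(P,u).$$
Adding these identities gives (4.7), with

$$
\begin{aligned}
f&=Q(p,u)-Q(P,u), & g&=\tfrac nr\big(S(P,u)-S(p,u)\big),\\
h&=\int_0^1W_u(p-s\varepsilon d,u)\,ds, & \mathcal R&=\big(W(P,u)-W(p,u)\big)P_r .
\end{aligned}
$$

The claims about $h$ are clear. Those about $f$ and $g$ follow from (4.3), (4.4) and $\|\varepsilon d\|_{L^2}\le C\sqrt\varepsilon$. Here $p^\beta$ and $|P|^\beta$ are bounded in $L^2(\mathcal K)$ because $2\beta<1$.

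To estimate $\mathcal R$, take
$$w(y)=\frac{\omega\big((|y|+\varepsilon)/L_K\big)}{|y|+\varepsilon}.$$
Then $\int w\,dy\le8/\beta$, so Proposition 6 applies uniformly in $K$ and $\varepsilon$. By (4.5),
$$|\mathcal R|\le C\Big(\varepsilon(d^2+1)\,\omega(Y/L_K)\Big)^{1/2}\Big(\varepsilon\,w(P)P_r^2/\rho\Big)^{1/2}.$$
The Cauchy–Schwarz inequality and $\mathcal D_K\le E$ complete the proof. $\square$

The next lemma takes the place of the cubic velocity estimate in [CP1, CW].

**Lemma 9.** *For an exhausting sequence with $\varepsilon_j\to0$ and a compact $\mathcal K\subset G$,*
$$\lim_{K\to\infty}\limsup_{j\to\infty}\iint_{\mathcal K}\rho_ju_j^2\,\mathbf 1_{|u_j|>4K}=0.$$

*Proof.* Choose $\Psi$ odd, with $\Psi=0$ on $[-1,1]$, $0\le\Psi'\le1$, and $\Psi'(s)=1$ for $|s|\ge2$. Then $H$ is odd in $u$ and $0\le H_u\le K$. Since $\pi$ is even, $H_u\ge K/2$ for $|u|\ge2K$. Hence
$$\tfrac14\rho u^2\mathbf 1_{|u|>4K}\le u\eta^\psi/K\le\rho u^2 .$$
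Put $M=|u|+\rho^\theta$, so that $\rho M^2\le C(\rho u^2+p)$. Since $\psi$ vanishes on $[-K,K]$, we have, using (4.3),
$$|\eta^\psi|\le\rho M^2,\qquad|Q(p,u)|+|S(p,u)|\le CKp\,\mathbf 1_{M>K}.$$

Suppose $\mathcal K\subset[\tau,T]\times\{r_0\le r\le r_1\}$ with $\tau,r_0>0$, and fix $\delta>0$. Let $\phi(r)\ge0$ be the piecewise linear function that vanishes for $r\le r_0$, has slope $1$ on $[r_0,r_1]$, and then has slope $-\delta$ until it reaches zero. Let $\zeta(t)$ be the cutoff used in Proposition 6, and let $\mathcal K_\delta=\operatorname{supp}(\zeta\phi)$.

Test (4.7) with $\zeta\phi/K$ and use (4.8). For large $j$ this gives

$$
\frac14\iint_{\mathcal K}\rho u^2\mathbf 1_{|u|>4K}\le\delta\iint\zeta\rho u^2+C_\delta\Big(\frac1K+\sqrt{\varepsilon_j}+\iint_{\mathcal K_\delta}p\,\mathbf 1_{M>K}\Big).
$$

By the global energy bound, the first term on the right is at most $C\delta$, with $C$ independent of $\delta$. For every $\ell>0$,
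$$p\,\mathbf 1_{M>K}\le\kappa\rho^{\gamma+1}/\ell+\kappa\ell^{\gamma-1}\rho M^2/K^2 .$$
By Lemma 4, the last integral therefore tends to zero as $K\to\infty$, uniformly in large $j$. Let $j\to\infty$, then $K\to\infty$, and finally $\delta\to0$. $\square$

## 5. Reduction of Young measures

The compactness framework of [CP1] assumes a bound on $\rho|u|^3$, so we give a direct reduction to (F3). The strategy of first bounding the support by a three-point identity comes from [CP1].

For $\psi\in C_c(\mathbb R)$, the estimate $\pi(I)\le C|I|^{1/2}$ gives

$$
|\eta^\psi|+|q^\psi|\le C\|\psi\|_\infty\big(\rho+\rho^{(\gamma+3)/4}\big),\tag{5.1}
$$

where $C$ depends on the support of $\psi$. In particular, $\eta^\psi$ and $q^\psi$ are continuous functions of $(\rho,m)\in[0,\infty)\times\mathbb R$, where $m=\rho u$, when extended by zero to $\rho=0$.

**Lemma 10.** *Let $\nu$ be a probability measure on $\{(\rho,m):\rho>0\}\cup\{(0,0)\}$ with $\langle\rho^{\gamma+1}\rangle<\infty$. If (2.1) holds for all generators in $C_c^\infty(\mathbb R)$, then $\nu$ is a Dirac mass.*

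*Proof.* We may assume $\nu(\rho>0)>0$. Put $s_\pm=u\pm\rho^\theta$. By (F3), it suffices to show that $s_+$ is bounded above and $s_-$ is bounded below, $\nu$-a.e. on $\{\rho>0\}$. By symmetry we treat only $s_+$.

Let $\chi(s)=c_\gamma[(s_+-s)(s-s_-)]^\Lambda$ on $(s_-,s_+)$ and $\chi=0$ elsewhere, where $c_\gamma$ is the normalizing constant of $\pi$. A change of variables in (1.4) gives
$$\eta^\psi=\int\chi\psi\,ds,\qquad q^\psi=\int(\theta s+(1-\theta)u)\chi\psi\,ds.$$
For generators $\psi_i,\psi_k$ it follows that

$$
B_{ik}:=\eta_iq_k-\eta_kq_i=\theta\iint(s'-s)\,\chi(s)\chi(s')\,\psi_i(s)\psi_k(s')\,ds\,ds'.\tag{5.2}
$$

Relation (2.1) implies

$$
\langle\eta_k\rangle\langle B_{il}\rangle=\langle\eta_i\rangle\langle B_{kl}\rangle+\langle\eta_l\rangle\langle B_{ik}\rangle.\tag{5.3}
$$

Choose $A\ge1$ and $0\le\psi_1\le1$ supported in $[-A,A]$ with $\langle\eta_1\rangle>0$. For $R\ge2A$, choose $0\le\psi_2\le1$ supported in $[R,4R]$ and equal to $1$ on $[2R,3R]$. Let $\psi_3\ge0$ be any generator supported in $(8R,\infty)$. We claim that, pointwise in $(\rho,u)$,

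$$
B_{23}\ge c_0\sqrt R\,B_{13},\qquad c_0=c_0(A,\gamma)>0.\tag{5.4}
$$

We may assume $B_{13}>0$, so that $s_-<A$ and $s_+>8R$. For $s\in[-A,A]$, $\tilde s\in[2R,3R]$ and $s'\ge8R$, the ratio $(s'-\tilde s)/(s'-s)$ lies in $[\frac12,1]$. This includes $s'=s_+$. Hence (5.4) reduces to
$$\int_{2R}^{3R}(\tilde s-s_-)^\Lambda\,d\tilde s\ge c_1\sqrt R\int_{\max(-A,s_-)}^A(s-s_-)^\Lambda\,ds$$
for some $c_1(A,\gamma)>0$. There are three cases.

- If $\Lambda\ge0$, the inequality follows from monotonicity of the integrand.
- If $\Lambda<0$ and $s_-\ge-2A$, the right integral is at most $C(A,\gamma)$. The left one is at least $R(4R)^\Lambda$, and $\Lambda>-\frac12$.
- If $\Lambda<0$ and $s_-<-2A$, then $\tilde s-s_-\le5R(s-s_-)$, and we again use $\Lambda>-\frac12$.

This proves (5.4). Since $B_{12}\ge0$ and $\eta_2\le\rho$, (5.3) gives
$$\langle\rho\rangle\langle B_{13}\rangle\ge\langle\eta_1\rangle\langle B_{23}\rangle\ge c_0\sqrt R\,\langle\eta_1\rangle\langle B_{13}\rangle .$$
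Fix $R$ so large that $c_0\sqrt R\langle\eta_1\rangle>\langle\rho\rangle$. Then $\langle B_{13}\rangle=0$ for every such $\psi_3$.

Now let $\psi_0(s)=s\psi_1(s)$. By (5.2), $|B_{03}|\le AB_{13}$, so $\langle B_{03}\rangle=0$. Then (5.3) with $(i,k,l)=(1,0,3)$ gives $\langle\eta_3\rangle\langle B_{10}\rangle=0$. On the other hand, symmetrizing (5.2) gives
$$B_{10}=\frac\theta2\iint(s'-s)^2\chi(s)\chi(s')\psi_1(s)\psi_1(s')\,ds\,ds',$$
which is positive wherever $\eta_1>0$. Hence $\langle\eta_3\rangle=0$ for every $\psi_3$. This means that $s_+\le8R$, $\nu$-a.e. on $\{\rho>0\}$. $\square$

## 6. Proof of Theorem 2

**Strong convergence.** Pass to a subsequence along which $(\rho_j,m_j)$ generates a Young measure $\nu_{t,r}$ on $(0,\infty)^2$. By (3.2), Lemma 4 and lower semicontinuity,
$$\langle\rho^{\gamma+1}+m^2/\rho\rangle<\infty\quad\text{for a.e. }(t,r).$$
In particular $m=0$ almost surely on $\{\rho=0\}$.

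Let $\psi\in C_c^\infty(\mathbb R)$. By (5.1) and Lemma 4, the fields $(r^n\eta_j^\psi,r^nq_j^\psi)$ are bounded in $L^s_{\rm loc}$ with
$$s=\frac{4(\gamma+1)}{\gamma+3}>2.$$
Apply Proposition 8 and (4.3) with $K=1$. They show that the $(t,r)$-divergences of these fields are sums of $\partial_r(r^nf_j)$, which tends to zero in $H^{-1}_{\rm loc}$, and terms bounded in $L^1_{\rm loc}$.

By (F2), relation (2.1) holds for a.e. $(t,r)$. By (5.1) and separability, the exceptional set can be chosen independently of the generators. Lemma 10 shows that $\nu_{t,r}$ is a Dirac mass. After a further extraction, $(\rho_j,m_j)\to(\rho,m)$ a.e. By Lemma 4, $\rho_j\to\rho$ in $L^\gamma_{\rm loc}(G)$.

Set $u=m/\rho$ on $\{\rho>0\}$, $u=0$ elsewhere, and $V=\sqrt\rho\,u\hat x$. Then $V_j\to V$ a.e. on $\{\rho>0\}$. We have
$$|V_j|^2\le16K^2\rho_j+\rho_ju_j^2\mathbf 1_{|u_j|>4K}.$$
By Lemma 9, the sequence $|V_j|^2$ is therefore locally equi-integrable in $G$, and it tends to zero locally in $L^1$ on $\{\rho=0\}$. So $V_j\to V$ in $L^2_{\rm loc}(G)$. Lemma 5 now gives convergence in $\mathcal X$ and the assertion about the Euler equations.

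**The renormalized energy inequality.** Take $\Psi=\Psi_*$, and write $\eta_K,q_K,S_K$ for the corresponding functions. They satisfy
$$|\eta_K|+|q_K|+|S_K|\le CK(\rho+\rho u^2+p).$$
For fixed $K$, they therefore converge in $L^1_{\rm loc}$ along the sequence.

Let $\phi\in C_c^\infty(G)$ be supported in a fixed compact set. Passing to the limit in (4.7) gives $|\mathcal M_K(\phi)|\le C\|\phi\|_\infty$, so $\mathcal M_K$ is a Radon measure. If $\phi\ge0$, then $h\ge0$ and (4.8) give
$$\mathcal M_K(\phi)\le C\|\phi\|_\infty\sqrt{\delta_K},\qquad\delta_K:=\liminf_{j\to\infty}\mathcal D_{K,j}.$$

The sums $\sum_{k\ge0}\omega(Y/L_{2^k})$ are bounded uniformly in $Y>0$. Fatou's lemma and (3.2) yield $\sum_k\delta_{2^k}<\infty$. Also $\delta_K\le C\delta_{2^k}$ for $2^k\le K<2^{k+1}$. Hence $\delta_K\to0$, which proves (1.5).

**The classical energy inequality.** Since $\Psi_*$ is even, $Q(p,0)=0$. Since $0\le\Psi_*''\le1$, we have $|Q_u(p,u)|\le p$ and $0\le\eta_K\le\eta^*$. Thus
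$$|q_K|\le|q^*|,\qquad|S_K|\le2p|u|\le2|q^*| .$$
Moreover $(\eta_K,q_K,S_K)\to(\eta^*,q^*,0)$ pointwise as $K\to\infty$. On any open subset of $G$ where $q^*$ is locally integrable, dominated convergence and (1.5) give $\partial_t\eta^*+\operatorname{div}(q^*\hat x)\le0$. $\square$

## 7. Proof of Theorem 1

We first construct the viscous solutions, with $\varepsilon\in(0,1]$ fixed. In Steps 1–4 constants may depend on $\varepsilon$. The annular approximation follows [H1, JZ], and the density argument adapts that of Lions [L].

**Step 1: approximation.** Let $a_j=1/j$ and $b_j=j$, for $j\ge3$. On $\Omega_j$, approximate $\rho_0$ in $L^\gamma$ by a smooth positive radial function $\rho_{0j}$ that is constant near each boundary sphere. Approximate $V_0$ in $L^2$ by a radial field $V_{0j}\in C_c^\infty(\Omega_j)$. Make both errors, and the resulting error in the energy on $\Omega_j$, at most $1/j$.

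With $U_{0j}=V_{0j}/\sqrt{\rho_{0j}}$, (F1) gives an exhausting sequence with data $(\rho_0,V_0)$. By (3.2), which also controls $u_j/r$ in $L^2$, we may assume that $U_j\rightharpoonup U$ in $L^2(0,T;H^1_{\rm loc}(\mathbb R^N))$ for all $T$. Put $d=\operatorname{div}U$. Overlines will denote weak limits along subsequences.

The mass coordinates satisfy $\partial_rX_j=\rho_jr^n$ and $\partial_tX_j=-m_jr^n$. They are therefore bounded in $W^{1,1}_{\rm loc}((0,\infty)^2)$, and we may assume that they converge a.e.

Fix $\vartheta\in C_c^\infty(0,\infty)$ with $0\le\vartheta\le1$. Set $g_j=\sqrt{\rho_j}\,\vartheta(X_j)$ in $\Omega_j$ and $g_j=0$ outside. Since $\dot X_j=0$,

$$
\partial_tg_j+\operatorname{div}(g_jU_j)=\tfrac12g_jd_j,\qquad\partial_tg_j^2+\operatorname{div}(g_j^2U_j)=0.\tag{7.1}
$$

Changing variables to $X_j$ gives $\sup_t\int g_j^2\le C$. With the energy bound, this gives $\sup_t\int g_j^2|U_j|\le C$.

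For $r\le1$, Hölder's inequality gives $X_j\le Cr^{N(1-1/\gamma)}$. So all the $g_j$ vanish on a fixed ball about the origin. By Lemma 4, they are bounded in $L^{2\gamma+2}_{\rm loc}((0,\infty)\times\mathbb R^N)$. Let $g=\overline{g_j}$ and $\varrho=\overline{g_j^2}$, so that $\varrho\ge g^2$.

**Step 2: the effective flux.** Let $T_k$ denote truncation to $[-k,k]$. Apply Proposition 6 with any positive admissible $w$. Together with the local mass bound and Cauchy–Schwarz, it shows that $\partial_rT_k(P_j)$ is locally bounded in $L^2_tL^1_r$. By (7.1) and (F4),
$$\overline{g_jT_k(P_j)}=g\,\overline{T_k(P_j)}.$$
The $P_j$ are bounded in $L^{(\gamma+1)/\gamma}_{\rm loc}(G)$, and $\frac1{2\gamma+2}+\frac\gamma{\gamma+1}<1$. We may therefore let $k\to\infty$ and obtain $\overline{g_jP_j}=g\,\overline{P_j}$.

The functions $\sqrt\rho$ and $p(\rho)$ are both increasing, and $\vartheta(X_j)$ converges a.e. Chebyshev's integral inequality for the Young measure of $\rho_j$ gives $\overline{g_jp_j}\ge g\,\overline{p_j}$. Since $\varepsilon d_j=p_j-P_j$, it follows that

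$$
\overline{g_jd_j}\ge g\,d.\tag{7.2}
$$

**Step 3: strong convergence of the density.** By (F4), $\overline{g_jU_j}=gU$ and $\overline{g_j^2U_j}=\varrho U$. Pass to the limit in (7.1), apply (F5) to the first equation, and use (7.2). The defect $\sigma=\varrho-g^2$ then satisfies
$$\partial_t\sigma+\operatorname{div}(\sigma U)\le0,\qquad0\le\sigma\le\varrho,\qquad\text{in }(0,\infty)\times\mathbb R^N.$$

The initial values $g_j(0)$ converge strongly in $L^2_{\rm loc}$, say to $g_0$. For $\phi\in C_c^\infty(\mathbb R^N)$, (7.1) gives
$$\Big|\int(g_j(t)-g_j(0))\phi\Big|+\Big|\int(g_j^2(t)-g_j^2(0))\phi\Big|\le C_\phi\sqrt t\qquad(t\le1).$$
Thus $g(t)\rightharpoonup g_0$ and $\varrho(t)\rightharpoonup g_0^2$ as $t\to0$, outside a null set of times. Weak lower semicontinuity then gives $\int\sigma(t)\phi\to0$ for $\phi\ge0$. Consequently, for a.e. $t$,
$$\int\sigma(t)\phi\le\|\nabla\phi\|_\infty\int_0^t\!\!\int\varrho|U|\le Ct\,\|\nabla\phi\|_\infty .$$
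Letting $\phi\uparrow1$ with $\|\nabla\phi\|_\infty\to0$ gives $\sigma=0$. Hence $g_j\to g$ strongly in $L^2_{\rm loc}(G)$.

We now remove the cutoff $\vartheta$. If $C_R$ bounds $X_j$ on $\{r\le R\}$, then
$$\int_{\Omega_j\cap\{|x|<R\}}|\rho_j-g_j^2|\le C\int_0^{C_R}\big(1-\vartheta(X)^2\big)\,dX,$$
with $C$ independent of $\vartheta$. The right side can be made arbitrarily small, uniformly in $j$ and $t$. So $(\rho_j)$ is precompact in $L^1_{\rm loc}(G)$. By Lemma 4, a subsequence converges to some $\rho$ in $L^s_{\rm loc}(G)$ for every $s<\gamma+1$.

**Step 4: the velocity.** Step 3 gives $V_j\rightharpoonup V:=\sqrt\rho\,U$ and $m_j\rightharpoonup\rho u$. Locally, $m_j$ is bounded in $L^\infty_tL^{2\gamma/(\gamma+1)}_r$ and $u_j$ is bounded in $L^2_tH^1_r$. The momentum equation bounds $\partial_tm_j$ in $L^1_tW^{-1,1}_r$.

By (F4), $|V_j|^2=m_ju_j\to|V|^2$ in distributions. So $V_j\to V$ in $L^2_{\rm loc}(G)$. By Lemma 5, the subsequence converges in $\mathcal X$ to a finite-energy solution of (1.1) with data $(\rho_0,V_0)$. We call this solution $(\rho^\varepsilon,V^\varepsilon)$.

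**Step 5: the inviscid limit.** Let $\varepsilon_k\to0$. For each $k$, choose an annular flow from the sequence defining $(\rho^{\varepsilon_k},V^{\varepsilon_k})$. Take it with index $j\ge k$, and within distance $1/k$ of that solution in a fixed metric on $\mathcal X$.

The chosen flows form an exhausting sequence with data $(\rho_0,V_0)$ and viscosities tending to zero. This sequence has the same limit points in $\mathcal X$ as $(\rho^{\varepsilon_k},V^{\varepsilon_k})$. Theorem 2 gives (a) and (b). $\square$
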